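\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.25in]{geometry}
\usepackage{hyperref}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\U}{\operatorname{U}}
\newcommand{\SU}{\operatorname{SU}}
\newcommand{\PU}{\operatorname{PU}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\eps}{\varepsilon}
\newcommand{\eoe}{\hfill$\diamond$}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\reptitle}{}
\newtheorem*{repinner}{\reptitle}
\newenvironment{restate}[1]{\renewcommand{\reptitle}{#1}\begin{repinner}}{\end{repinner}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

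\title[Finite solutions of equations over finite groups]{Finite solutions of equations with non-trivial content over finite groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
This paper proves that an equation over a finite group, in any number of unknowns, has a solution in a finite overgroup whenever deleting its coefficients leaves a non-trivial word. This settles the finite half of a conjecture of Klyachko and Thom, who proved it for words outside the third term of the lower central series. As an application, adding two generators and one arbitrary relator to a non-trivial finite group always gives a large group.
\end{abstract}

\maketitle

\section{Introduction}\label{s:intro}

The basic existence theorem for equations over a finite group $A$ is due to Gerstenhaber and Rothaus \cite{GR}. It says that a system whose vectors of exponent sums are linearly independent has a solution in a finite group containing $A$. The proof finds a solution in a unitary group by a degree argument, and then reduces it modulo a prime. It gives no information about an equation such as $xaybx^{-1}cy^{-1}=1$, in which every unknown has exponent sum zero.

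Let $F$ be the free group on $x_1,\ldots,x_n$. An equation over a group $A$ is an element $w\in A*F$, and its \emph{content} is the word $\eps(w)\in F$ obtained by deleting the coefficients. An equation with trivial content need not be solvable in any overgroup, as $xax^{-1}b^{-1}$ shows when $a$ and $b$ have different orders. Klyachko and Thom \cite{KT} conjectured that an equation with non-trivial content always has a solution in an overgroup of $A$, and that this overgroup may be taken to be finite when $A$ is finite.

For contents outside $[F,[F,F]]$, they proved the second assertion, and also the first for hyperlinear $A$. Their tool is the commutator map $\PU(p)\times\PU(p)\to\SU(p)$, which pulls the top cohomology class back non-trivially modulo $p$. Nitsche and Thom \cite{NT} later proved the first assertion for hyperlinear groups and all non-trivial contents. They solve a system indexed by an infinite covering space, so their method gives an infinite overgroup even when $A$ is finite. To our knowledge, the second assertion has remained open for contents in $[F,[F,F]]$, beginning with $[x_1,[x_1,x_2]]$. The first result of this paper proves it in full.

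\begin{restate}{Theorem \ref{t:main}$'$}
Every equation with non-trivial content over a finite group $A$ has a solution in a finite group containing $A$.
\end{restate}

The second result, from which the first is deduced, concerns systems. The \emph{content complex} of a system is the presentation $2$-complex whose generators are the unknowns and whose relators are the contents.

\begin{restate}{Theorem \ref{t:systems}$'$}
Suppose that the content complex of a finite system of equations over a finite group $A$ has a regular covering with virtually abelian deck group and vanishing second homology. Then the system has a solution in a finite group containing $A$.
\end{restate}

For the trivial covering this is the theorem of Gerstenhaber and Rothaus. The condition on the deck group cannot be omitted, already for two equations (Remark \ref{r:two}). Recall that a group is \emph{large} if a subgroup of finite index maps onto a non-abelian free group. Theorem \ref{t:main} has the following consequence, in which nothing is assumed about the relator.

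\begin{restate}{Corollary \ref{c:large}$'$}
If $A$ has a non-trivial finite quotient and $n\geq 2$, then $(A*F)/\langle\!\langle w\rangle\!\rangle$ is large for every $w\in A*F$.
\end{restate}

Our degree computation resembles an identity in Krepski's work on equivariant gerbes \cite[Lemma 4.1]{Kr}. On a compact simple Lie group, the pullback of the degree $3$ generator along the commutator map equals the difference $\partial_1^*x-\partial_0^*x$ of its pullbacks along the action map and the projection. In other words, the commutator detects the failure of the class to be equivariant. To construct an equivariant gerbe one wants this obstruction to vanish. To solve an equation one wants it to survive. For the conjugation action the obstruction is torsion, and it disappears on $[F,[F,F]]$ (Proposition \ref{p:conj}). Our proof uses a deck transformation $t$ of infinite order. The analogous obstruction is $(t-1)x$, which survives any number of further commutators. After passing first to a suitable finite covering, this works for every non-trivial word. The solutions so obtained live on an infinite cyclic covering. To make them descend, we pass to a finite field and find a solution on which a power of $t$ acts as a Frobenius map.

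Several ingredients have earlier sources. The lifting of an equation to a covering is taken from \cite{NT}, and goes back to Levin's use of wreath products \cite{Le}. Cyclic coverings, and coverings whose deck groups have no zero divisors in their group rings, were applied to word maps by Elkasapy--Thom \cite{ET} and Schneider--Thom \cite{ST}. The tower of subgroups in Proposition \ref{p:cover} is of the kind used by Agol \cite{Ag}. Borisov and Sapir \cite{BS} used Frobenius maps to construct finite quotients of groups. Proposition \ref{p:closed} is a form of an argument of Ovchinnikov, Pogudin and Scanlon \cite{OPS} for difference equations. The one deep result that we use in the proofs of the two theorems is Hrushovski's theorem on correspondences \cite{Hr,Va}. We do not treat the first half of the conjecture for arbitrary groups, and we give no bound on the order of the overgroup.

\bigskip

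Section \ref{s:prelim} fixes notation and states the quoted results. Section \ref{s:lifts} defines the lift of a system to a covering. In Section \ref{s:obs} we compute the obstruction for conjugation and for deck transformations, and we construct a suitable covering for each non-trivial word. In Section \ref{s:periodic} we construct periodic solutions and prove the results above.

\section{Preliminaries and notation}\label{s:prelim}

We write $[g,h]=ghg^{-1}h^{-1}$, and $H'=[H,H]$ and $H''=[H',H']$ for a group $H$. Throughout, $F$ is the free group on $x_1,\ldots,x_n$.

\subsection{Coverings of presentation complexes}\label{ss:covers}

A right $F$-set $\Omega$ determines a graph with vertex set $\Omega$ and an edge $(\omega,j)$ from $\omega$ to $\omega x_j$ for each $\omega\in\Omega$ and $1\leq j\leq n$. Reading a word $v\in F$ from the vertex $\omega$ traces a path to $\omega v$. Let
\[
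z(\omega,v)=\sum_f z_f(\omega,v)\,f
\]
be the resulting integral $1$-chain, where $f$ runs over the edges. It does not depend on the spelling of $v$.

Let $X$ be the presentation complex of $\langle x_1,\ldots,x_n\mid v_1,\ldots,v_r\rangle$, and suppose that each $v_k$ acts trivially on $\Omega$. Attaching a disc along the path of $v_k$ from $\omega$, for every pair $(\omega,k)$, gives a covering $X_\Omega\to X$, which may be disconnected. Since there are no $3$-cells,
\begin{equation}\label{eq:H2}
H_2(X_\Omega;\ZZ)=0\quad\Longleftrightarrow\quad\text{the cycles $z(\omega,v_k)$ are linearly independent.}
\end{equation}
Connected regular coverings are those for which $\Omega=Q$ is a quotient group of $F$. The deck group is then $Q$, acting by left multiplication.

A \emph{shift} on a non-empty $F$-set $\Omega$ is a permutation $t$ that commutes with $F$ and generates a free action of $\ZZ$ with finitely many orbits. It acts on edges by $t(\omega,j)=(t\omega,j)$.

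A group is \emph{locally indicable} if each of its non-trivial finitely generated subgroups maps onto $\ZZ$. By a theorem of Higman \cite{Hi}, the integral group ring of such a group has no zero divisors.

\subsection{Primitive classes}\label{ss:prim}

Let $U$ be a compact connected Lie group. A cohomology class $\xi$ of positive degree is \emph{primitive} if multiplication pulls it back to $\xi\otimes1+1\otimes\xi$. For maps $g,h\colon M\to U$, multiplied and inverted pointwise, we then have
\begin{equation}\label{eq:prim}
(gh)^*\xi=g^*\xi+h^*\xi,\qquad (g^{-1})^*\xi=-g^*\xi,
\end{equation}
and constant maps pull $\xi$ back to zero. The ring $H^*(\U(m);\QQ)$ is an exterior algebra on $m$ primitive classes of odd degree.

Let $G$ be compact, simple and simply connected. Then $G$ is $2$-connected and $H^3(G;\ZZ)\cong\ZZ$, so a generator $\eta$ of this group is primitive. Let $Z$ be a subgroup of the centre. For $v\in F'$, the word map $G^n\to G$ factors through a map
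\[
\tilde v\colon (G/Z)^n\to G.
\]
For the commutator we denote this map by $\tilde\phi\colon(G/Z)^2\to G$. The class $\tilde\phi^*\eta$ has finite order, equal to the \emph{basic level} $\ell_b$ of $G/Z$; see \cite{Kr08} and \cite[Section 4]{Kr}. Here $\ell_b$ is the least positive multiple of the basic inner product that is integral on the integral lattice of $G/Z$.

\subsection{Correspondences over finite fields}\label{ss:frob}

The following theorem is due to Hrushovski \cite{Hr}. A geometric proof is given in \cite[Theorem 0.1]{Va}.

\begin{theorem}\label{t:HV}
Let $P$ and $Y$ be irreducible schemes of finite type over $\overline{\FF}_q$, with $Y$ defined over $\FF_q$, and let $\mathrm{Fr}_q$ be the Frobenius map of $Y$. If $c_0,c_1\colon P\to Y$ are dominant morphisms, then for every sufficiently large $e$ there is a point $\gamma\in P(\overline{\FF}_q)$ with $c_1(\gamma)=\mathrm{Fr}_q^e(c_0(\gamma))$.
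\end{theorem}

\section{Equations and their lifts}\label{s:lifts}

This section sets up the passage between a system of equations and its lift to a covering.

\begin{definition}\label{d:system}
A \emph{system} over a group $A$ is a finite list $w_1,\ldots,w_r\in A*F$. A \emph{solution} in a group $H\supset A$ is a homomorphism $A*F\to H$ that is the inclusion on $A$ and kills every $w_k$. Let $\eps\colon A*F\to F$ be the retraction that kills $A$. The \emph{content complex} $X$ of the system is the presentation complex of $\langle x_1,\ldots,x_n\mid\eps(w_1),\ldots,\eps(w_r)\rangle$.
\end{definition}

Let $\Omega$ be an $F$-set on which the contents act trivially, and introduce an unknown $y_f$ for each edge $f$ of its graph.

\begin{definition}\label{d:lift}
Write $w=a_0x_{j_1}^{e_1}a_1\cdots x_{j_s}^{e_s}a_s$ with $a_i\in A$ and $e_i=\pm1$. Let $f_1,\ldots,f_s$ be the edges traversed in reading $x_{j_1}^{e_1}\cdots x_{j_s}^{e_s}$ from $\omega\in\Omega$. The \emph{lift of $w$ at $\omega$} is
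\[
w_\omega=a_0\,y_{f_1}^{e_1}\,a_1\cdots y_{f_s}^{e_s}\,a_s .
\]
The \emph{lifted system} consists of the equations $(w_k)_\omega=1$ for $1\leq k\leq r$ and $\omega\in\Omega$.
\end{definition}

The exponent sum of $y_f$ in $w_\omega$ is $z_f(\omega,\eps(w))$. If $t$ is a shift, then $w_{t\omega}$ is obtained from $w_\omega$ by replacing each $y_f$ with $y_{tf}$. We call a solution of the lifted system \emph{periodic} if, for some $\ell\geq1$, it satisfies $y_{t^\ell f}=y_f$ for all $f$.

\begin{lemma}\label{l:descent}
Suppose that $\Omega$ has a shift, and that the lifted system has a periodic solution in a finite group $L\supset A$. Then the original system has a solution in a finite group containing $A$.
\end{lemma}

\begin{proof}
Let $\ell$ be a period. The solution descends to the edges of the finite $F$-set $\overline\Omega=\langle t^\ell\rangle\backslash\Omega$. Let $A*F$ act from the right on the finite set $L\times\overline\Omega$ by
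\[
(g,\omega)\,a=(ga,\omega),\qquad (g,\omega)\,x_j=(g\,y_{(\omega,j)},\ \omega x_j).
\]
The group $A$ acts faithfully. By Definition \ref{d:lift},
\[
(g,\omega)\,w_k=\big(g\,(w_k)_\omega(y),\ \omega\,\eps(w_k)\big)=(g,\omega).
\]
This gives a solution in the symmetric group of $L\times\overline\Omega$.
\end{proof}

\section{The obstruction to equivariance and the degree of a word map}\label{s:obs}

A map to a closed connected oriented manifold is surjective if it pulls the top cohomology class back non-trivially. This section computes such pullbacks for word maps in terms of the failure of primitive classes to be equivariant.

\subsection{The conjugation action}\label{ss:conj}

We keep the notation of Section \ref{ss:prim}. An equation with coefficients in $G$ and content $v\in F'$ defines a map $(G/Z)^n\to G$, which is homotopic to $\tilde v$ because $G$ is connected. The method of \cite{KT} applies when $\tilde v$ pulls the top class back non-trivially. The next proposition shows how far this method can reach. The later proofs do not depend on it.

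\begin{proposition}\label{p:conj}
Let $v\equiv\prod_{i<j}[x_i,x_j]^{e_{ij}}$ modulo $[F,F']$. Then $\tilde v^*\eta=0$ if and only if $\ell_b$ divides every $e_{ij}$. In that case $\tilde v$ pulls the top class of $G$ back to zero. In particular, this holds for every $G/Z$ when $v\in[F,F']$.
\end{proposition}

\begin{proof}
Let $\partial_0,\partial_1\colon G/Z\times G\to G$ be the projection and the conjugation action. By the K\"unneth formula, a class in $H^3(G/Z\times G;\ZZ)$ is determined by its restrictions to $G/Z\times\{1\}$ and $\{1\}\times G$. The two maps agree on these subspaces, so $\partial_1^*\eta-\partial_0^*\eta=0$.

By \eqref{eq:prim}, the assignment $v\mapsto\tilde v^*\eta$ is a homomorphism on $F'$. The identity just proved shows that it is invariant under conjugation by $F$. It therefore vanishes on $[F,F']$, and
\[
\tilde v^*\eta=\sum_{i<j}e_{ij}\,\mathrm{pr}_{ij}^*\,\tilde\phi^*\eta ,
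\]
where $\mathrm{pr}_{ij}$ is the projection to the $i$-th and $j$-th factors. Setting all other coordinates equal to $1$ isolates the term $e_{ij}\tilde\phi^*\eta$. Since $\tilde\phi^*\eta$ has order $\ell_b$, the first claim follows. By Poincar\'e duality, the top class of $G$ is the cup product of $\eta$ with another integral class, which gives the second claim.
\end{proof}

\subsection{The action by deck transformations}\label{ss:deck}

From now on $A$ is finite of order $m$. We view it as a group of $m\times m$ permutation matrices through its regular representation. Thus $A\subset\U(m)$, and $A\subset\GL_m(R)$ for every non-zero commutative ring $R$.

Let $S$ be a finite set of edges containing those that occur in $w_\omega$, so that $w_\omega$ defines a map $\U(m)^S\to\U(m)$. For a primitive class $\xi\in H^*(\U(m);\QQ)$, let $\xi_f$ be its pullback along the projection to the factor $f\in S$. Applying \eqref{eq:prim} letter by letter gives
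\begin{equation}\label{eq:pull}
w_\omega^*\,\xi=\sum_{f\in S}z_f(\omega,\eps(w))\,\xi_f .
\end{equation}

For example, let $\Omega=\ZZ$ with $ix_1=i+1$, $ix_2=i$ and $ti=i+1$. The lift of $[x_1,x_2]$ at $i$ pulls $\xi$ back to $\xi_{tf}-\xi_f$, where $f=(i,2)$. This is again the failure of the class to be equivariant, now under $t$. The $k$-fold commutator $[x_1,[x_1,\ldots,[x_1,x_2]\ldots]]$ gives $(t-1)^k\xi_f$, which is non-zero for every $k$.

Formula \eqref{eq:pull} lets us apply the degree argument of \cite{GR} on a covering, as in \cite{NT}.

\begin{proposition}\label{p:degree}
If $H_2(X_\Omega;\ZZ)=0$, then any finitely many equations of the lifted system have a common solution in $\U(m)$.
\end{proposition}

\begin{proof}
Consider $N$ of the equations. By \eqref{eq:H2}, their vectors of exponent sums are linearly independent. Hence there are $N$ unknowns for which the $N\times N$ matrix $M$ of exponent sums is non-singular. Set the other unknowns equal to $1$. The equations then define a map $\U(m)^N\to\U(m)^N$.

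For each of the $m$ primitive generators $\xi$, formula \eqref{eq:pull} shows that this map acts by $M$ on the span of the $N$ classes $\xi_f$. The product of all these $mN$ classes of odd degree is a top class. The map therefore has degree $(\det M)^m\neq0$, and its image contains $(1,\ldots,1)$.
\end{proof}

\begin{remark}\label{r:finitecover}
If $v\in F'$ acts trivially on a finite non-empty $F$-set $\Omega$, then $\sum_\omega z(\omega,v)=0$. Indeed, the coefficient of $(\omega,j)$ in this sum is the exponent sum of $x_j$ in $v$. So Proposition \ref{p:degree} never applies to a finite covering when a content lies in $F'$. \eoe
\end{remark}

\subsection{A covering for each non-trivial word}\label{ss:cover}

An abelian covering is not enough in general, since $z(\omega,v)=0$ on every such covering when $v\in F''$. We show that a virtually abelian covering always suffices.

\begin{proposition}\label{p:cover}
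Let $1\neq v\in F$, and let $X$ be the presentation complex of $\langle x_1,\ldots,x_n\mid v\rangle$. Then $X$ has a regular covering $X_Q$ with $Q$ virtually abelian and $H_2(X_Q;\ZZ)=0$.
\end{proposition}

\begin{proof}
If $v\notin F'$, take $Q=1$. Suppose that $v\in F'$. Put $K_0=F$, and let $K_{i+1}$ be the subgroup generated by the squares of the elements of $K_i$. Each $K_i$ is normal in $F$, each $F/K_i$ is a finite $2$-group, and $K_i'\subset K_{i+1}$. Every normal subgroup of $2$-power index in $F$ contains some $K_i$. Since $F$ is residually a finite $2$-group, it follows that $\bigcap_iK_i=1$.

There is therefore a largest $i$ with $v\in K_i'$. Write $K=K_i$. The inclusion $K'\subset K_{i+1}$ gives $K''\subset K_{i+1}'$, so
\[
v\in K'\qquad\text{and}\qquad v\notin K''.
\]
Let $Q=F/K'$.This group contains the free abelian group $K/K'$ with finite index, and $v$ acts trivially on it.

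The graph of $Q$ has fundamental group $K'$ and first homology $K'/K''$. The cycle $z=z(1,v)$ represents the class of $v$, so it is non-zero. As left $\ZZ[Q]$-modules, the $2$-chains and $1$-chains of $X_Q$ are $\ZZ[Q]$ and $\ZZ[Q]^n$, and the boundary map is $a\mapsto az$. This map is injective if $\ZZ[Q]$ has no zero divisors. By Higman's theorem, it remains to show that $Q$ is locally indicable.

Let $S\subset Q$ be a non-trivial finitely generated subgroup, and let $\overline S$ be its image in $F/K$. If $\overline S=1$, then $S$ lies in $K/K'$ and maps onto $\ZZ$. Otherwise, let $H\subset F$ be the preimage of $\overline S$. Then $S\subset H/K'$ and $K'\subset H'$, so there are homomorphisms
\[
S\longrightarrow H/H'\longrightarrow \overline S/\overline S{}'
\]
whose composite is onto. The last group is non-trivial, because $\overline S$ is a non-trivial finite $2$-group. Thus $S$ has non-trivial image in $H/H'$. This group is free abelian, since $H$ is free. Hence $S$ maps onto $\ZZ$.
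\end{proof}

Next we reduce the number of infinite directions in the covering to one.

\begin{lemma}\label{l:cyclic}
Let $X$ be a finite presentation complex with a regular covering $X_Q$ such that $Q$ is virtually abelian and $H_2(X_Q;\ZZ)=0$. Then $X$ has a covering $X_\Omega$ such that $\Omega$ has a shift and $H_2(X_\Omega;\ZZ)=0$.
\end{lemma}

\begin{proof}
If $Q$ is finite, take $\Omega=\ZZ\times Q$, with $F$ acting on the second factor and $t$ translating the first.

Otherwise $Q$ has a finitely generated free abelian subgroup $B\neq1$ of finite index. The boundary map $C_2(X_Q)\to C_1(X_Q)$ is an injective map of finitely generated free modules over the integral domain $\ZZ[B]$. Its matrix therefore has a non-zero minor $\Delta\in\ZZ[B]$ whose size is the rank of $C_2(X_Q)$. Choose an epimorphism $\psi\colon B\to\langle t\rangle\cong\ZZ$ that is injective on the finite support of $\Delta$. Then $\psi(\Delta)\neq0$ in $\ZZ[t,t^{-1}]$.

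Let $\Omega=(\ker\psi)\backslash Q$. The left action of $B/\ker\psi=\langle t\rangle$ is free, commutes with $F$, and has $[Q:B]$ orbits, so $t$ is a shift. The cellular chain complex of $X_\Omega$ is $\ZZ[t,t^{-1}]\otimes_{\ZZ[B]}C_*(X_Q)$. Its boundary map in degree $2$ has the non-zero minor $\psi(\Delta)$, and so it is injective.
\end{proof}

\section{Periodic solutions over finite fields}\label{s:periodic}

On an $F$-set with a shift, the lifted system is a recurrence relation. Proposition \ref{p:degree} provides arbitrarily long solutions of this recurrence over $\CC$. We now convert these into a periodic solution over a finite field.

\subsection{Closed paths in a correspondence}\label{ss:paths}

Let $\partial_0,\partial_1\colon E\to V$ be morphisms of affine schemes of finite type over $\ZZ$. Over any field, we view the points of $V$ as vertices, and a point $e$ of $E$ as an arrow from $\partial_0e$ to $\partial_1e$. Paths of length $\ell\geq1$ are the points of the $\ell$-fold fibre product
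\[
E_\ell=E\times_V\cdots\times_VE .
\]
We also write $\partial_0,\partial_1\colon E_\ell\to V$ for the initial and terminal vertex. A path $\gamma$ is \emph{closed} if $\partial_0\gamma=\partial_1\gamma$.

\begin{lemma}\label{l:recurrent}
Suppose that $E_\ell(\overline\QQ)\neq\emptyset$ for all $\ell$. Then there are an integer $\ell\geq1$ and irreducible Zariski closed subsets $Y\subset V(\overline\QQ)$ and $P\subset E_\ell(\overline\QQ)$ such that $\partial_0(P)$ and $\partial_1(P)$ are both dense subsets of $Y$.
\end{lemma}

\begin{proof}
Let $D\subset V(\overline\QQ)$ be closed and let $c\geq1$. A \emph{$(D,c)$-chain of size $s$} is a concatenation of $s$ paths, called its links, each of which has length between $1$ and $c$ and has both ends in $D$. The $s+1$ successive ends of the links are the \emph{stops} of the chain. Call $D$ \emph{recurrent} if, for some $c$, there are $(D,c)$-chains of every size.

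The set $V(\overline\QQ)$ is recurrent by hypothesis. Since it is Noetherian, there is a minimal recurrent closed subset $Y$, which is non-empty. Fix a corresponding $c$. We use minimality in the following form.
\begin{itemize}
\item[$(*)$] Let $D\subset Y$ be closed and let $b\geq2$. If any $b$ consecutive stops of any $(Y,c)$-chain include a point of $D$, then $D=Y$.
\end{itemize}
To see this, cut a long $(Y,c)$-chain at its stops in $D$ and discard the two end pieces. This gives $(D,bc)$-chains of arbitrarily large size, so $D$ is recurrent.

Suppose that $Y=Y_1\cup Y_2$ with both $Y_i$ closed and proper. Since $Y_1$ is not recurrent, there is a $b\geq2$ for which no $(Y_1,c)$-chain of size $b-1$ exists. Any $b$ consecutive stops of a $(Y,c)$-chain then include a point outside $Y_1$, and hence a point of $Y_2$. This contradicts $(*)$, so $Y$ is irreducible.

Now consider the irreducible components $P$ of the closed sets
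\[
\{\gamma\in E_\ell(\overline\QQ):\partial_0\gamma\in Y,\ \partial_1\gamma\in Y\},\qquad 1\leq\ell\leq c .
\]
There are finitely many of them. If the lemma fails, then for each $P$ one of $\partial_0(P)$ and $\partial_1(P)$ lies in a proper closed subset of $Y$. The union $D$ of these subsets is proper, because $Y$ is irreducible. Every link of a $(Y,c)$-chain belongs to some $P$, and so has an end in $D$. This contradicts $(*)$ with $b=2$.
\end{proof}

\begin{proposition}\label{p:closed}
Suppose that $E_\ell(\CC)\neq\emptyset$ for all $\ell$. Then for all but finitely many primes $p$ there is a closed path over $\overline\FF_p$.
\end{proposition}

\begin{proof}
By the Nullstellensatz, $E_\ell(\overline\QQ)\neq\emptyset$ for all $\ell$. Let $\ell$, $Y$ and $P$ be as in Lemma \ref{l:recurrent}. Choose a number field over which $Y$ and $P$ are defined, and let $\mathcal O$ be its ring of integers. Let $\mathcal Y\subset V_{\mathcal O}$ and $\mathcal P\subset(E_\ell)_{\mathcal O}$ be the closures of $Y$ and $P$, with their reduced structures. Then $\partial_0$ and $\partial_1$ map $\mathcal P$ to $\mathcal Y$.

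Dominance and geometric irreducibility are constructible properties of fibres \cite[9.6.1 and 9.7.7]{EGA}. Hence, for all but finitely many primes $\mathfrak p$ of $\mathcal O$, the geometric fibres of $\mathcal Y$ and $\mathcal P$ at $\mathfrak p$ are irreducible, and both maps between them are dominant. Fix such a prime, and let $\FF_q$ be its residue field, of characteristic $p$. Theorem \ref{t:HV} gives a path $\gamma\in E_\ell(\overline\FF_p)$ and an integer $e\geq1$ such that
\begin{equation}\label{eq:twist}
\partial_1\gamma=\sigma(\partial_0\gamma),
\end{equation}
where $\sigma$ raises all coordinates to the power $q^e$.

Since $E$, $V$, $\partial_0$ and $\partial_1$ are defined over $\ZZ$, the map $\sigma$ takes paths to paths and commutes with $\partial_0$ and $\partial_1$. The coordinates of $\gamma$ lie in a finite field, so $\sigma^j\gamma=\gamma$ for some $j\geq1$. By \eqref{eq:twist}, the paths $\gamma,\sigma\gamma,\ldots,\sigma^{j-1}\gamma$ concatenate to a closed path.
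\end{proof}

\subsection{Descent to a finite covering}\label{ss:descent}

Let $w_1,\ldots,w_r$ be a system over the finite group $A$, with content complex $X$. Suppose that $X$ has a regular covering with virtually abelian deck group and vanishing second homology. By Lemma \ref{l:cyclic}, there is an $F$-set $\Omega$ with a shift $t$ such that $H_2(X_\Omega;\ZZ)=0$. Choose representatives $\omega_1,\ldots,\omega_d$ for the orbits of $t$.

For $i\in\ZZ$, collect the unknowns attached to the edges $(t^i\omega_a,j)$, for $1\leq a\leq d$ and $1\leq j\leq n$, into a single unknown $\mathbf y_i\in\GL_m^{dn}$. Let $\mathcal E_i$ be the set of lifted equations at the vertices $t^i\omega_1,\ldots,t^i\omega_d$. There is an $R\geq1$ such that $\mathcal E_0$ involves only $\mathbf y_{-R},\ldots,\mathbf y_R$. The set $\mathcal E_i$ is obtained from $\mathcal E_0$ by adding $i$ to all indices.

The coefficients of these equations are permutation matrices. Hence $\mathcal E_0$ defines a closed subscheme $E\subset(\GL_m^{dn})^{2R+1}$ over $\ZZ$. Put $V=(\GL_m^{dn})^{2R}$, and define $\partial_0,\partial_1\colon E\to V$ by
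\begin{align*}
\partial_0(\mathbf y_{-R},\ldots,\mathbf y_R)&=(\mathbf y_{-R},\ldots,\mathbf y_{R-1}),\\
\partial_1(\mathbf y_{-R},\ldots,\mathbf y_R)&=(\mathbf y_{-R+1},\ldots,\mathbf y_R).
\end{align*}
A path of length $\ell$ is the same as a sequence $\mathbf y_{-R},\ldots,\mathbf y_{R+\ell-1}$ that satisfies $\mathcal E_0,\ldots,\mathcal E_{\ell-1}$. By Proposition \ref{p:degree}, such sequences exist over $\CC$ for every $\ell$.

Proposition \ref{p:closed} now gives a closed path over some $\overline\FF_p$, say of length $\ell$. Being closed means that
\[
\mathbf y_{i+\ell}=\mathbf y_i\qquad\text{for }-R\leq i\leq R-1 .
\]
The sequence therefore extends to an $\ell$-periodic sequence indexed by $\ZZ$. The extension satisfies $\mathcal E_0,\ldots,\mathcal E_{\ell-1}$, and hence every $\mathcal E_i$. It involves finitely many matrices, so it is a periodic solution of the lifted system in a finite group $\GL_m(\FF_{p^s})\supset A$. Lemma \ref{l:descent} completes the proof of the following theorem.

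\begin{theorem}\label{t:systems}
Let $w_1,\ldots,w_r$ be a system over a finite group $A$. Suppose that its content complex has a regular covering $X_Q$ with $Q$ virtually abelian and $H_2(X_Q;\ZZ)=0$. Then the system has a solution in a finite group containing $A$.
\end{theorem}

By Proposition \ref{p:cover}, the hypothesis holds for every single equation with non-trivial content. This proves our main result.

\begin{theorem}\label{t:main}
Let $A$ be a finite group, and let $w\in A*F$ satisfy $\eps(w)\neq1$. Then $w=1$ has a solution in a finite group containing $A$.
\end{theorem}

\begin{remark}\label{r:two}
Over a finite group, a system is solvable in some overgroup whenever any covering of its content complex has vanishing second homology \cite{NT}. The overgroup cannot always be taken to be finite. Let
\[
\beta(u,s)=(sus^{-1})\,u\,(sus^{-1})^{-1}u^{-2}
\]
be Baumslag's relator \cite{Ba}. If $\beta(u,s)=1$ in a finite group and $u$ has order $k$, then $k$ divides $2^k-1$, which forces $k=1$. Hence, for $1\neq a\in A$, the system
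\[
\beta(x_1,x_2)=1,\qquad \beta(x_1a,x_3)=1
\]
has no solution in a finite overgroup. Its content complex consists of two copies of the presentation complex of $\beta$, glued along the circle $x_1$. Each copy is aspherical by Lyndon's theorem, since $\beta$ is not a proper power. The circle is $\pi_1$-injective in each by the Freiheitssatz. So the union is aspherical, and its universal covering has $H_2=0$. \eoe
\end{remark}

\subsection{Quotients by one relator}\label{ss:apps}

In this subsection $A$ is an arbitrary group. For $w\in A*F$, put $\Gamma=(A*F)/\langle\!\langle w\rangle\!\rangle$.

\begin{corollary}\label{c:profinite}
If $\eps(w)\neq1$, then the map of profinite completions $\widehat A\to\widehat\Gamma$ is injective. If moreover $A$ is residually finite, then $w=1$ has a solution in a residually finite group containing $A$.
\end{corollary}

\begin{proof}
Let $N$ be a normal subgroup of finite index in $A$. The image of $w$ in $(A/N)*F$ has the same content as $w$. By Theorem \ref{t:main}, there is a homomorphism from $\Gamma$ to a finite group $H_N$ whose restriction to $A$ has kernel $N$. Thus $\Gamma$ induces the full profinite topology on $A$, which is the first claim. If $A$ is residually finite, then it embeds in $\prod_NH_N$, which gives the second.
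\end{proof}

The theorem of Baumslag and Pride \cite{BP} says that a finitely presented group with at least two more generators than relators is large. Our last corollary is a relative version of it. For non-trivial torsion-free $A$ and $n\geq2$, Klyachko \cite{Kl} proved that $\Gamma$ has the weaker property of being SQ-universal.

\begin{corollary}\label{c:large}
If $A$ has a non-trivial finite quotient and $n\geq2$, then $\Gamma$ is large for every $w\in A*F$.
\end{corollary}

\begin{proof}
A group with a large quotient is large, so we may assume that $A$ is finite and non-trivial. If $\eps(w)=1$, then $\Gamma$ maps onto $F$. Otherwise, Theorem \ref{t:main} gives an epimorphism from $A*F$ to a finite group that kills $w$ and is injective on $A$. Let $K$ be its kernel and let $N$ be the index of $K$.

The group $K$ meets every conjugate of $A$ trivially, so it is free. Since $A*F$ has Euler characteristic $1/|A|-n$, the rank of $K$ is $1+N(n-1/|A|)$. The normal closure of $w$ in $A*F$ is the normal closure in $K$ of $N$ conjugates of $w$. The image of $K$ in $\Gamma$ therefore has a presentation in which the number of generators exceeds the number of relators by
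\[
1+N\Big(n-1-\frac1{|A|}\Big)>1 .
\]
This integer is at least $2$, so the image of $K$ is large by \cite{BP}. It has finite index in $\Gamma$, and hence $\Gamma$ is large.
\end{proof}

\end{document}
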